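\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathcal R}
\newcommand{\stat}[2]{\par\bigskip\noindent\textbf{#1}.---\textit{#2}\par\medskip}
\newcommand{\pf}{\noindent\textit{Proof}.---}
\begin{document}

\begin{center}
\textbf{COMPACT K\"AHLER MANIFOLDS WITH SPLIT TANGENT BUNDLE,\\
WITHOUT INTEGRABILITY}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\textsc{Introduction}}
\bigskip

Let $X$ be a compact K\"ahler manifold, $\tilde X$ its universal cover, and $T_X=V_1\oplus\cdots\oplus V_k$ a decomposition into holomorphic subbundles. Beauville conjectured that it comes from a product decomposition of $\tilde X$ when all its partial sums are integrable ([Be]). Druel proved this for $X$ projective and the $V_i$ of rank one, and removed the integrability hypothesis when $X$ is also minimal ([Dr]). After further cases ([BPT], [H1], [DPPT]), OpenAI proved the conjecture for two integrable summands of any rank ([O1]). Integrability is automatic if $X$ is projective and either not uniruled ([H1]) or rationally connected ([O2]), but it fails in general. Summands of rank one are treated without it in [BPT], and H\"oring studied the general fibres of the rational quotient in [H2]. This work describes $\tilde X$ for an arbitrary decomposition.

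Manifolds are connected and paths are piecewise real analytic. A \textit{connection} on a holomorphic submersion is a holomorphic subbundle complementary to the fibres. It is \textit{complete} if parallel transport along every path is defined on the whole fibre. Let $Y_1,\dots,Y_k$ be complex manifolds and let $G_i$ be a group of automorphisms of $Y_i$. We call a complex manifold $M$ a \textit{product of the $Y_i$ twisted by the $G_i$} if it carries holomorphic fibre bundles $E_i\to M$ with fibre $Y_i$ and structure group $G_i$, connections $\nabla_i$ on them, and holomorphic sections $s_i$, such that:
\begin{itemize}
\item[(T1)] $\nabla_i$ is complete and its parallel transports belong to $G_i$;
\item[(T2)] the map $(\nabla_is_i)_i:T_M\to\bigoplus_i s_i^*T_{E_i/M}$ is an isomorphism; this defines the \textit{canonical decomposition} of $T_M$;
\item[(T3)] for $x\in M$, every path in $E_{i,x}$ starting at $s_i(x)$ is the development of a path starting at $x$ and tangent to the $i$-th summand.
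\end{itemize}
The \textit{development} of a path $c$ is obtained by transporting $s_i(c(t))$ back to $c(0)$ along $c$. This is Ehresmann's description of Cartan connections ([E]), with a model that need not be homogeneous. If $M$ and the $Y_i$ are simply connected and the $\nabla_i$ are flat, the $s_i$ define a map $M\to\prod Y_i$. It is \'etale by (T2) and a covering by (T3), so $M$ is an ordinary product.

\stat{Theorem 1}{Let $X$ be a compact K\"ahler manifold and $T_X=V_1\oplus\cdots\oplus V_k$ any holomorphic decomposition. There are simply connected complex manifolds $Y_i$, dense open subsets $Y_i^0\subset Y_i$, and proper submersions $f_i:Y_i^0\to B_i$ with rationally connected fibres, with the following properties. Let $G_i$ be the group of automorphisms of $Y_i$ that map each fibre of $f_i$ onto itself.\\
\textup{(a)} $\tilde X$ is a product of the $Y_i$ twisted by the $G_i$, and its canonical decomposition is the lift of the given one.\\
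\textup{(b)} $\nabla_i$ is flat if and only if $\bigoplus_{j\ne i}V_j$ is integrable.\\
\textup{(c)} A dense open subset of $\tilde X$ maps onto $\prod B_i$ and is isomorphic to $\prod Y_i^0$ locally over this base.}

Thus the only possible twisting is along rationally connected subvarieties. If the partial sums are integrable, or if $X$ is not uniruled, we obtain an ordinary product. The two theorems of [Dr] and the main theorem of [O1] are therefore special cases. We deduce two further results.

\stat{Theorem 2}{Let $X$ be a compact K\"ahler manifold with $T_X=V_1\oplus V_2$, and assume only that $V_2$ is integrable. The leaves of $V_2$ in $\tilde X$ are then the fibres of a locally trivial holomorphic fibration with simply connected base and fibre, and $V_1$ is a complete connection on it.}

\stat{Theorem 3}{Let $X$ be a simply connected compact K\"ahler manifold and $T_X=V_1\oplus\cdots\oplus V_k$ any holomorphic decomposition. The $Y_i$ are then compact K\"ahler, and there is an isomorphism of graded algebras and of Hodge structures
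$$H^*(Y_1\times\cdots\times Y_k,\Q)\simeq H^*(X,\Q)$$
which sends the Chern classes of $Y_i$ to those of $V_i$. In particular, $X$ has the rational homotopy type of $\prod Y_i$.}

The proof rests on completing two paths, tangent to complementary summands, to a rectangle, as in the work of Blumenthal and Hebda on foliations ([BH]). The continuation method used for this (Lemmas 2 and 3 and Proposition 1) is due to OpenAI ([O1]). That paper works in local product charts, which do not exist here, and we replace them by two local existence theorems for differential equations. We then use the rectangles to split the base of the rational quotient, to construct the $E_i$ on a dense open set, and to extend them across the degenerate fibres.

\bigskip
\centerline{\textsc{Proof of the Theorems}}
\bigskip

We fix a K\"ahler metric on $X$, put $M=\tilde X$, and use the same letter for a sheaf on $X$ and its lift to $M$. The disc $\{|z|<r\}$ is written $\Delta_r$, and $\Delta=\Delta_1$.

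Consider first a decomposition $T_X=V\oplus V'$, with projectors $P$ and $P'$. As in [O1], a \textit{box} is a holomorphic map $\Phi(z,w)$ from an open subset of $\C^2$ to $X$ or $M$ such that $\Phi_z\in V$ and $\Phi_w\in V'$. In the coordinates $(u,v)$ given by $z=u+v$, $w=u-v$, this condition is equivalent to
\begin{equation}\label{cauchy}
\Phi_v=(P-P')\Phi_u .
\end{equation}
A formal version of this Cauchy problem is used in [O2].

\stat{Lemma 1}{There is $\eta\in(0,1)$ with the following properties.\\
\textup{(a)} A holomorphic germ $\gamma(u)$ is the restriction to $v=0$ of a unique germ of box. If $\gamma$ is defined on $\Delta$ and $\|\gamma'\|\le1$, this box is defined for $|u|,|v|<\eta$.\\
\textup{(b)} Let $a$ and $b$ be holomorphic germs of curves tangent to $V$ and $V'$ respectively, with $a(0)=b(0)$. There is a unique germ of box with $\Phi(z,0)=a(z)$ and $\Phi(0,w)=b(w)$. If $a$ and $b$ are defined on $\Delta$ and $\|a'\|,\|b'\|\le\eta$, this box is defined on $\Delta^2$.\\
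In both cases the box depends holomorphically on parameters.}

\pf We work in finitely many charts covering $X$. Assertion (a) is the Cauchy--Kovalevskaya theorem for (\ref{cauchy}).

For (b), write $P_z,P_w$ for the derivatives of the matrix $P\circ\Phi$. Differentiating $P'\Phi_z=0$ in $w$ and $P\Phi_w=0$ in $z$, and adding, we find that a box satisfies
\begin{equation}\label{goursat}
\Phi_{zw}=P_w\Phi_z-P_z\Phi_w .
\end{equation}
This determines its Taylor series from $a$ and $b$. The right-hand side is bilinear in $(\Phi_z,\Phi_w)$, with coefficients holomorphic in $\Phi$. Consider the holomorphic maps on $\Delta^2$ with $\Phi(0,0)=a(0)$ and $\sup(|\Phi_z|+|\Phi_w|)\le C\eta$, where the constant $C$ depends only on the charts. For $\eta$ small, the operator
$$\Phi\longmapsto a(z)+b(w)-a(0)+\int_0^z\!\!\int_0^w(P_w\Phi_z-P_z\Phi_w)$$
is a contraction of this set for the supremum norm of the first derivatives. Its fixed point solves (\ref{goursat}) and depends holomorphically on parameters.

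Put $\xi=P'\Phi_z$ and $\zeta=P\Phi_w$. The identities $P\,dP=dP\,P'$ and $P'dP=dP\,P$ give
$$\xi_w=-P_w\xi-P_z\zeta,\qquad \zeta_z=P_w\xi+P_z\zeta .$$
Since $\xi(z,0)=0$ and $\zeta(0,w)=0$, induction on the order of vanishing at the origin gives $\xi=\zeta=0$. So $\Phi$ is a box. The case of arbitrary germs follows by rescaling $z$ and $w$.

\stat{Lemma 2}{A box defined on a Hartogs figure, in any affine coordinates of $\C^2$, extends to a box on the corresponding bidisc.}

\pf A meromorphic map from a domain of $\C^2$ to a compact K\"ahler manifold extends meromorphically to the envelope of holomorphy ([I]). We exclude points of indeterminacy as in [O2]. Suppose that $z=w=0$ is one, and resolve it by blowing up points, obtaining a holomorphic map $\Psi$. Then $(P\,d\Psi)\wedge dz=0$ and $(P'd\Psi)\wedge dw=0$. At a general point of an exceptional curve $C$ we can write $z=h^m$, where $h$ is a local equation of $C$ and $m\ge1$. Hence $(P\,d\Psi)\wedge dh=0$, and $P\,d\Psi$ vanishes on $T_C$. The same holds for $P'd\Psi$. So $\Psi$ is constant on the exceptional fibre, and there was no indeterminacy.

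\stat{Lemma 3}{For every $A>0$ there is $\kappa>0$ such that, if $\gamma:\Delta_R\to X$ is holomorphic of area at most $A$, the box of Lemma 1(a) is defined for $|u|,|v|<\kappa R$.}

\pf Equation (\ref{cauchy}) is invariant under dilations, so we may take $R=1$. There are $\varepsilon_0,c_0>0$ such that every holomorphic map $g:\Delta_r\to X$ of area less than $\varepsilon_0$ satisfies $\|g'(0)\|\le c_0/r$ ([MS], Lemma 4.3.1). Cut $\{1/2<|u|<1\}$ into $n>A/\varepsilon_0$ annuli of equal width. One of them has area less than $\varepsilon_0$; let $|u|=r$ be its middle circle. Within distance $1/(8n)$ of this circle we have $\|\gamma'\|\le8nc_0$. By Lemma 1(a), rescaled and applied at each point of the circle, the box exists on
$$\{r-\kappa<|u|<r+\kappa,\ |v|<\kappa\},$$
where $\kappa<1/(8n)$ depends only on $A$. It also exists near the disc $\{|u|\le r+\kappa,\ v=0\}$. These boxes agree by uniqueness, and Lemma 2 applies.

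\stat{Proposition 1}{Let $a,b:\Delta\to X$ be holomorphic, tangent to $V$ and $V'$ respectively, with $a(0)=b(0)$. There is a unique box $\Phi:\Delta^2\to X$ with $\Phi(z,0)=a(z)$ and $\Phi(0,w)=b(w)$. It depends holomorphically on parameters.}

\pf Fix an even integer $m\geq 2$ and put $D_\lambda=\{|z|^m+|w|^m<\lambda\}$. The box exists on $D_\lambda$ for small $\lambda$. Suppose that it exists on $D_\lambda$, with $\lambda<1$. We show that it extends to a ball around each boundary point $(z_0,w_0)$. Since $D_\lambda$ is convex, these extensions glue, and $\lambda$ can be increased. The box then exists on $D_1$ for every $m$, hence on $\Delta^2$.

Suppose that $w_0=0$; the case $z_0=0$ is symmetric. Take $z_1$ close to $z_0$ with $|z_1|<|z_0|$, and apply Lemma 1(b) at $(z_1,0)$ to $a$ and $\Phi(z_1,\cdot)$. We may rescale the two variables separately. We thus get a box on $\{|z-z_1|<\varepsilon,\ |w|<\delta\}$, where $\varepsilon$ does not depend on $z_1$. For $|z_1-z_0|<\varepsilon$ this is the required extension.

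Suppose that $z_0w_0\ne0$. After an affine change of $z$ and one of $w$, the point is the origin and $D_\lambda$ is given near it by $\operatorname{Re}v+O(|u|^2+|v|^2)<0$. Fix a small $c>0$. For real $t<0$ close to $0$, the disc $\{|u|\le r(t),\ v=t\}$ with $r(t)=c\sqrt{-t}$ lies in $D_\lambda$. Let $A(t)$ be its area under $\Phi$. By (\ref{cauchy}) we have $\|\Phi_v\|\le C\|\Phi_u\|$, where $C=\sup_X\|P-P'\|$. The K\"ahler form is closed, so Stokes' formula gives
$$A'(t)\le\bigl(r'(t)+C\bigr)\int_{|u|=r(t)}\|\Phi_u\|^2\,|du| .$$
As $r'(t)\to-\infty$, the area stays bounded when $t\to0^-$. Lemma 3 extends $\Phi$ to the bidisc of centre $(u,v)=(0,t)$ and radius $\kappa c\sqrt{-t}$, with $\kappa$ independent of $t$. This bidisc contains the origin when $|t|$ is small.

Now let $a$ and $b$ depend holomorphically on a parameter $\nu$. Fix $\nu_0$ and $(z_*,w_*)\in\Delta^2$, and put $(z_j,w_l)=(jz_*/n,lw_*/n)$ for $0\le j,l\le n$. Consider the two coordinate discs of radius $3/n$ centred at $(z_j,w_l)$. For $n$ large, the restrictions of $\Phi_{\nu_0}$ to them have, after rescaling, derivatives less than $\eta/2$. If $\Phi_\nu$ is holomorphic in $\nu$ near $\nu_0$ on these two discs, Lemma 1(b) shows that it is so on a slightly smaller bidisc. That bidisc contains the corresponding $z$-disc at $(z_j,w_{l+1})$ and $w$-disc at $(z_{j+1},w_l)$. We conclude by induction on $j+l$, letting the radii decrease from $3/n$ to $2/n$.

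\bigskip
A \textit{$V$-path} is a path tangent to $V$. Paths $c_\nu$ form a \textit{family} if, locally in the complex parameter $\nu$, their pieces extend holomorphically in $(t,\nu)$. We use two elementary facts, valid on any complex manifold.
\begin{itemize}
\item[(P1)] Two homotopic paths are linked by finitely many connected families with fixed ends. To see this, subdivide a homotopy and interpolate linearly in convex charts.
\item[(P2)] Take finitely many paths, possibly with common ends, and cut them into pieces contained in charts. Move the vertices independently, keeping any chosen ends fixed, and interpolate the displacement linearly along each piece. This gives a family in which $\nu\mapsto c_\nu(t)$ is a submersion, except at the fixed ends. By Sard's theorem, almost all its members avoid a given proper analytic subset, except perhaps at those ends.
\end{itemize}
A \textit{rectangle} is a continuous map $[0,1]^2\to M$ which is the restriction of a box on each cell of some grid.

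\stat{Corollary 1}{A $V$-path $a$ and a $V'$-path $b$ in $M$ with the same origin are the sides $\Phi(\cdot,0)$ and $\Phi(0,\cdot)$ of a unique rectangle $\Phi_{a,b}$. Any path $c$ in $M$ is the diagonal of a unique rectangle $\Phi_c$. Both rectangles vary holomorphically in families.}

\pf Each analytic piece extends to a convex neighbourhood of its interval in $\C$, and such a neighbourhood is conformally a disc. Proposition 1 therefore fills a cell uniquely from two adjacent sides, and the box lifts to $M$. This gives $\Phi_{a,b}$. For $\Phi_c$, Lemma 1(a) fills the diagonal cells of a fine enough grid. The other cells are then filled in order of distance from the diagonal.

\bigskip
We call $\Phi_c(0,1)$ the \textit{corner} of $c$. It is joined to $c(0)$ by a $V'$-path and to $c(1)$ by a $V$-path. Note that $\Phi_c(0,t)$ is the corner of $c|_{[0,t]}$.

\stat{Lemma 4}{Let $b_\nu$ be a family of $V'$-paths, and let $J=\partial_\nu b_\nu|_{\nu=0}$.\\
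\textup{(a)} Let $\mathcal G\supset V'$ be an integrable subbundle defined near $b_0$. If $J\in\mathcal G$ at one point of the path, then $J\in\mathcal G$ at every point.\\
\textup{(b)} If $J\in V$ everywhere and $J$ vanishes at one point, then $J=0$.}

\pf For (a), a local first integral $h$ of $\mathcal G$ is constant along each $b_\nu$, so $dh(J)$ is constant. For (b), differentiating $P\dot b_\nu=0$ in $\nu$ gives $P\dot J=-(\partial_JP)\dot b_0$ in a chart. Differentiating $J=PJ$ in $t$ then gives $\dot J=(\partial_{\dot b_0}P)J-(\partial_JP)\dot b_0$. This is a homogeneous linear differential equation for $J$.

\bigskip
We return to $T_X=V_1\oplus\cdots\oplus V_k$. For $I\subset\{1,\dots,k\}$, let $I'$ be its complement and put $V_I=\bigoplus_{i\in I}V_i$.

A rationally connected compact K\"ahler manifold is projective, simply connected, and has no non-zero holomorphic form of positive degree. Since $\chi(\mathcal O)=1$, every \'etale covering map from such a manifold is an isomorphism. Rational connectedness is preserved in smooth K\"ahler families: as $h^{2,0}=0$, these are locally projective. See [C] and [K], IV.3.

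\stat{Lemma 5 {\normalfont([O2] Corollary 1.2, using [H1] Theorem 1.4)}}{Every decomposition of the tangent bundle of a rationally connected projective manifold into two subbundles is induced by a decomposition of the manifold into a product.}

Let $\rho:X\dashrightarrow Z$ be the rational quotient ([C]). It restricts to a proper submersion $X^0\to Z^0$ between dense Zariski open sets, with rationally connected fibres, and $Z$ is not uniruled ([GHS]). By Hironaka's flattening theorem, we may take $Z$ smooth and K\"ahler, and such that no divisor of $X$ is mapped into a subset of codimension at least two. Let $\R\subset T_X$ be the saturated subsheaf extending $\ker d\rho$. The next proof adapts arguments of H\"oring ([H1], [H2]).

\stat{Proposition 2}{We have $\R=\bigoplus_i\R_i$, where $\R_i=\R\cap V_i$. For every $I$, the sheaves $\R_I=\bigoplus_{i\in I}\R_i$ and $V_I+\R$ are integrable, and the leaves of $\R_I$ in $X^0$ are compact and rationally connected.}

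\pf A fibre of $X^0\to Z^0$ has trivial normal bundle and no non-zero holomorphic $1$-form. Every endomorphism of $T_X$ therefore preserves its tangent bundle, and hence preserves $\R$. This gives the decomposition of $\R$. The assertions on $\R_I$ follow from Lemma 5.

The projectors induce endomorphisms of $\rho^*T_{Z^0}$. These descend to $Z^0$, since the fibres are compact and connected, and they are meromorphic on $Z$ because their pull-backs are meromorphic on $X$. Their images extend to saturated subsheaves $W_i\subset T_Z$.

We use two positivity theorems. A compact K\"ahler manifold $Z$ that is not uniruled has pseudo-effective canonical bundle ([Ou], Theorem 1.1). Every torsion-free quotient of $\Omega^1_Z$ then has pseudo-effective determinant ([CaP], Theorem 1.4). The projective cases are in [BDPP] and [CP]. Thus $\det W_i^*$ is pseudo-effective.

Put $N_i=V_i/\R_i$, of rank $d$. By the choice of $Z$, outside a subset of codimension two in $X$ the map $\rho$ is holomorphic and takes values in the locus where $W_i$ is a subbundle. There $d\rho$ gives a generically bijective map $N_i\to\rho^*W_i$. Hence $\det N_i^*$ is $\rho^*\det W_i^*$ twisted by an effective divisor, and it is pseudo-effective. By [De], on a compact K\"ahler manifold the kernel of a non-zero section of $\Omega^d\otimes L^{-1}$ is integrable whenever $L$ is pseudo-effective. Applied to $\det N_i^*\to\Omega^d_X$, this shows that $V_{\{i\}'}+\R$ is integrable. Finally, $V_I+\R$ is the intersection of these sheaves for $i\notin I$.

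\bigskip
Let $M_I\subset M$ be the union of the compact simply connected leaves of $\R_I$ in the open set where $\R_I$ is a subbundle. By Reeb stability, $M_I$ is open and its leaves are the fibres of a proper submersion $q_I:M_I\to Q_I$ onto a manifold. The set $M_I$ contains the preimage of $X^0$, so it is dense and connected, and all fibres of $q_I$ are rationally connected. The projectors preserve $\ker dq_I$, so they descend to $Q_I$. For $I=\{1,\dots,k\}$ we write $q:M^0\to B$. We fix $x_0\in M^0$ and put $o=q(x_0)$.

\stat{Lemma 6}{A $V_{I'}$-path that meets $M_I$ is contained in $M_I$. If $I$ and $K$ are disjoint, then $M_{I\cup K}=M_I\cap M_K$.}

\pf Take $V=V_I$ and $V'=V_{I'}$. The sheaf $\mathcal G=V'+\R=V'\oplus\R_I$ is saturated and integrable, and has the same singular set as $\R_I$. A $V'$-path is locally a trajectory of a time-dependent holomorphic section of $V'$, whose flow preserves $\mathcal G$. So a $V'$-path that starts in the regular set stays there.

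Let $b$ be a $V'$-path with $b(0)\in M_I$, and let $L_w$ be the leaf of $\R_I$ through $b(w)$. For a path $a$ in $L_0$ starting at $b(0)$, the rectangle $\Phi=\Phi_{a,b}$ lies in the regular set. Lemma 4(a) gives $\Phi_z\in\mathcal G\cap V=\R_I$, so $\Phi(1,w)\in L_w$ for all $w$. When $a$ varies in $L_0$, the variation of the $V'$-path $\Phi(1,\cdot)$ therefore lies in $\R_I\subset V$. By Lemma 4(b), it vanishes at $w=1$ if and only if it vanishes at $w=0$. Since $L_0$ is simply connected, (P1) and (P2) show that $a(1)\mapsto\Phi(1,1)$ is a well-defined holomorphic immersion $L_0\to L_1$. It is an \'etale covering because $L_0$ is compact, hence an isomorphism. Thus $b(1)\in M_I$.

Lemma 5, applied to the fibres of $q_{I\cup K}$, gives $M_{I\cup K}\subset M_I\cap M_K$. Conversely, let $L$ be the leaf of $\R_I$ through a point of $M_I\cap M_K$. By the first part, $M_I\cap M_K$ is a union of fibres of $q_I$, and also of $q_K$. On this set $\R_{I\cup K}$ is regular, and is the preimage under $q_K$ of a regular foliation. The map $q_K$ is \'etale from $L$ to a leaf of that foliation, so this leaf is isomorphic to $L$. Its preimage under $q_K$ is a compact simply connected leaf of $\R_{I\cup K}$.

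\stat{Proposition 3}{There is a decomposition $B=B_1\times\cdots\times B_k$ with $dq(V_i)=T_{B_i}$. For every $I$, the induced map $M^0\to B_I=\prod_{i\in I}B_i$ extends to a submersion $p_I:M_I\to B_I$, and each fibre of $p_I$ is a single leaf of $V_{I'}+\R$.}

\pf Take again $V=V_I$ and $V'=V_{I'}$. Let $c$ be a path from $x\in M_I$ to $x'\in M_{I'}$. By Lemma 6, its corner lies in $M_I\cap M_{I'}=M^0$. Let $c$ vary with fixed ends. Lemma 4(a), applied to the two sides that end at the corner, shows that the variation of the corner lies in
$$(V'+\R)\cap(V+\R)=\R .$$
As $M$ is simply connected, the image of the corner in $B$ depends only on $(x,x')$. This defines a holomorphic map $\mu_I:M_I\times M_{I'}\to B$. The same argument applies when $x$ and $x'$ move in fibres of $q$. Hence $\mu_I$ induces a holomorphic map $m_I:B\times B\to B$.

The partial sums of the decomposition $T_B=\bigoplus dq(V_i)$ are integrable by Proposition 2, so $B$ has a compatible product chart at $o$. Using short paths, we see that $m_I(y,y')=(y_I,y'_{I'})$ for $y,y'$ near $o$. The map $\pi_i=m_{\{i\}}(\cdot,o)$ is thus idempotent near $o$, hence everywhere. Its image $B_i$, being a holomorphic retract, is a connected submanifold of $B$. The map $(\pi_1,\dots,\pi_k):B\to\prod B_i$ and the map
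$$(y_1,\dots,y_k)\longmapsto m_{\{1\}}\bigl(y_1,m_{\{2\}}(y_2,\dots m_{\{k\}}(y_k,o)\dots)\bigr)$$
are mutually inverse near the base points, hence everywhere. The equality $dq(V_i)=T_{B_i}$ and the formula for $m_I$ also extend by analytic continuation.

Put $p_I=\mu_I(\cdot,x_0)$. By density of $M^0$, it takes values in $B_I$ and is constant on the leaves of $V'+\R$. A point $x\in M_I$ is joined by a $V'$-path to the connected set $q^{-1}(p_I(x))$. So each fibre of $p_I$ is one leaf, and it meets $M^0$. The rank of $p_I$ is constant along a leaf, so $p_I$ is a submersion.

\bigskip
We now fix $i$ and take $V=V_i$, $V'=\bigoplus_{j\ne i}V_j$. We write $M_i,p_i$ for the objects attached to $\{i\}$, and $M',Q',B',q',p'$ for those attached to its complement. The map $p'$ induces a submersion $\bar p:Q'\to B'$ with connected fibres. Its vertical bundle is $dq'(V)$, and $dq'(V')$ is a connection on it.

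Let $Y_i$ be the fibre of $\bar p$ through $q'(x_0)$, and put $Y_i^0=Y_i\cap q'(M^0)$. The map $q$ induces a proper submersion $q'(M^0)\to B_i\times B'$ with rationally connected fibres. Its restriction to $Y^0_i$ is our map $f_i:Y_i^0\to B_i$, and this defines $G_i$.

\stat{Lemma 7}{The connection on $\bar p$ is complete. Parallel transport preserves $q'(M^0)$ and its projection to $B_i$. In particular, $\bar p$ is a locally trivial fibration with fibre $Y_i$ and structure group $G_i$, and $Y_i^0$ is dense in $Y_i$.}

\pf Let $\beta$ be a path in $B'$, and let $e\in Q'$ lie over $\beta(0)$. The map $p'$ is a surjective submersion with connected fibres. After inserting constant pieces in $\beta$, we can therefore lift it to a path $c$ in $M'$ with $q'(c(0))=e$. The point $\Phi_c(0,t)$ is joined to $c(t)$ by a $V$-path, so it lies in $M'$ (Lemma 6) and over $\beta(t)$. Thus $q'(\Phi_c(0,\cdot))$ is the horizontal lift of $\beta$ starting at $e$.

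This lift is the image of a $V'$-path, and such paths preserve $M_i$ and $p_i$. This proves the second assertion. Transport along the radii of a coordinate ball in $B'$ trivializes $\bar p$ holomorphically. The density of $Y_i^0$ then follows from that of $q'(M^0)$.

\bigskip
Let $(E,\nabla)$ be the pull-back of this bundle with connection by $p':M'\to B'$. The map $q'$ is a section $s$ of $E$. Its covariant derivative vanishes on $V'$ and is an isomorphism on $V$. The curvature of $\nabla$ vanishes when one argument lies in $V$, since $dp'(V)=0$.

\stat{Proposition 4}{The triple $(E,\nabla,s)$ extends holomorphically to $M$, with structure group $G_i$, and it satisfies \textup{(T1)} and \textup{(T3)}. At every point, $\nabla s$ vanishes on $V'$ and is an isomorphism on $V$. In a local trivialization of $E$,
\begin{equation}\label{locus}
x\in M_i\iff s(x)\in Y_i^0,\qquad\text{and then}\quad f_i(s(x))=p_i(x).
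\end{equation}}

\pf We first define transport along paths that may leave $M'$. Write $cd$ for the path $c$ followed by $d$. If $c$ is a path in $M$ with $c(1)\in M'$, its corner lies in the fibre of $p'$ through $c(1)$. Put
$$\sigma(c)=q'(\Phi_c(0,1))\in E_{c(1)} .$$
Suppose that also $c(0)\in M'$, and let $e\in E_{c(0)}$. Choose a path $a$ in a fibre of $p'$ from a point of $q'^{-1}(e)$ to $c(0)$, and put $\tau_c(e)=\sigma(ac)$. Locally, $a$ can be chosen to vary holomorphically with $e$ and $c(0)$. So $\sigma(c)$ and $\tau_c(e)$ vary holomorphically in families.

If $c$ is contained in $M'$, the proof of Lemma 7 shows that $\tau_c$ is parallel transport and that $\sigma(c)=\tau_c(s(c(0)))$. The set $M\setminus M'$ lies in a proper analytic subset. By (P2) and continuity, the following properties therefore hold whenever their terms are defined:
\begin{itemize}
\item $\tau_c(e)$ does not depend on $a$;
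\item $\tau_{cd}=\tau_d\tau_c$ and $\sigma(cd)=\tau_d(\sigma(c))$;
\item $\tau_c$ and $\sigma(c)$ are unchanged when a path $dd^{-1}$ is inserted at any point of $c$, so that $\tau_c$ is invertible;
\item $\tau_c\in G_i$ if $c$ is a loop at $x_0$.
\end{itemize}

Cover $M$ by coordinate balls $U$. For $x\in U$, let $c^U_x$ be the segment from $x$ to the centre, followed by a fixed path to $x_0$. The maps $x\mapsto\tau_{(c_x^U)^{-1}c_x^{U'}}\in G_i$ are holomorphic on the whole of $U\cap U'$, and they form a cocycle. They define a bundle on $M$, which the maps $\tau_{c^U_x}$ identify with $E$ over $M'$. The maps $x\mapsto\sigma(c_x^U)$ define a section extending $s$. The corner of $c^U_x$ is joined to $x$ by a $V'$-path, so Lemma 6 gives (\ref{locus}).

For a path $c$ in $U$ from $x$ to $x'$, let $g(c)\in G_i$ be the value of $\tau$ on the loop $(c^U_x)^{-1}c\,c^U_{x'}$. Take for $c$ the segment $[x,x']$, and differentiate in $x'$ at $x'=x$. This gives a holomorphic connection on $U\times Y_i$ that agrees with $\nabla$ over $U\cap M'$. These connections glue by density. For any $c$ and any $y\in Y_i$, the path $t\mapsto g(c|_{[0,t]})y$ is horizontal: this holds when $c$ lies in $M'$, and in general by (P2). This proves (T1). By density, $\nabla s$ still vanishes on $V'$, and the curvature still vanishes when one argument lies in $V$.

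We prove (T3). Suppose first that $x\in M'$, and let $\Lambda$ be the fibre of $p'$ through $x$. Over $\Lambda$ the bundle with connection is trivial, and $s$ is the proper submersion $q':\Lambda\to E_x$. The bundle $V$ is a connection on this submersion, complete by properness. The horizontal lift of a path in $E_x$ has that path as its development.

For arbitrary $x$, the corner $x_1$ of a path from $x$ to $x_0$ lies in $M'$, and there is a $V'$-path $b$ from $x_1$ to $x$. Let $\beta$ be a path in $E_x$ starting at $s(x)=\tau_b(s(x_1))$. Choose a $V$-path $a$ from $x_1$ with development $\tau_b^{-1}\beta$. The pull-back of $\nabla$ by $\Phi_{a,b}$ is flat, because the $z$-derivative of the rectangle lies in $V$. The pull-back of $s$ is parallel in the $w$-direction. The $V$-path $\Phi_{a,b}(\cdot,1)$ therefore has development $\beta$.

Taking initial velocities, we see that $\nabla s:V\to s^*T_{E/M}$ is surjective at every point. The ranks are equal, so it is an isomorphism.

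\bigskip
\noindent\textit{Proof of Theorem 1}.---Proposition 4, applied to each $i$, gives triples $(E_i,\nabla_i,s_i)$ satisfying (T1), (T2) and (T3), whose canonical decomposition is the given one.

Let us show that $Y_i$ is simply connected. Let $\Lambda_i$ be the fibre of $p'$ through $x_0$, and let $\ell$ be a loop in $Y_i$ based at $y\in Y_i^0$. After inserting constant pieces, $\ell$ lifts to a loop in $\Lambda_i$, which bounds a disc in $M$. The $G_i$-bundle $E_i$ is topologically trivial over this disc. On the boundary, its trivialization differs from $E_i|_{\Lambda_i}=\Lambda_i\times Y_i$ by a loop $g(t)$ in $G_i$, and we may assume $g(0)=1$. The section $s_i$ over the disc contracts the loop $g(t)\ell(t)$. The class of this loop is the product of the classes of $\ell$ and of $g(t)y$. The latter loop lies in a fibre of $f_i$, which is simply connected. So $\ell$ is contractible. This proves (a).

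If $\nabla_i$ is flat, then $V'=\ker\nabla_is_i$ is locally the kernel of a submersion, so it is integrable. If $V'$ is integrable, so is $dq'(V')$. Then $\nabla_i$ is flat over $M'$, hence over $M$. This proves (b).

By Lemma 5, the map from $M^0$ to the fibre product over $B$ of the $k$ manifolds $q_{\{i\}'}(M^0)$ is an isomorphism on each fibre, hence an isomorphism. By Lemma 7, the $i$-th of these manifolds is isomorphic to $Y_i^0\times B_{\{i\}'}$ locally over $B$. This proves (c).

\bigskip
\noindent\textit{Proof of Theorem 2}.---The connection $\nabla_1$ is flat and complete, so $E_1=M\times Y_1$. The section $s_1$ becomes a submersion $M\to Y_1$ with vertical bundle $V_2$. Condition (T3) says that the connection $V_1$ on it is complete. Radial transport shows that it is a locally trivial fibration, and its fibres are connected because $Y_1$ is simply connected. The fibre through $x_0$ is a leaf of the flat connection $V_2$ on the proper submersion $\Lambda_2\to Y_2$. It is therefore isomorphic to the simply connected manifold $Y_2$.

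\stat{Lemma 8 {\normalfont(Blanchard's argument, [Bl])}}{Let $Y$ be a compact K\"ahler manifold with $b_1(Y)=0$. Every graded derivation $D$ of $H^*(Y,\C)$ of degree $-d<0$ is zero.}

\pf Let $\omega$ be a K\"ahler class and $n=\dim Y$. We have $D\omega=0$: for $d\ne2$ it lies in a zero group, and for $d=2$ we apply $D$ to $\omega^{n+1}=0$. If $\alpha$ is primitive of degree $j$, it follows that $\omega^{n-j+1}D\alpha=0$. Multiplication by $\omega^{n-j+d}$ is injective in degree $j-d$, so $D\alpha=0$. The primitive classes and $\omega$ generate the algebra.

\bigskip
\noindent\textit{Proof of Theorem 3}.---Here $M=X$, and cohomology has rational coefficients. By (\ref{locus}), the fibres of each $p_j$ are closed in $X$. So $\Lambda_i=\bigcap_{j\ne i}p_j^{-1}(o_j)$ is a compact K\"ahler manifold. The base $Y_i$ of the submersion $\Lambda_i\to Y_i$ is then compact. It is K\"ahler: if the fibres have dimension $d$, integrate the $(d+1)$-th power of a K\"ahler form along them.

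Since $b_1(Y_i)=0$, the group $\operatorname{Aut}^0(Y_i)$ is linear algebraic, and the stabilizer of a compact submanifold is an algebraic subgroup ([F]). The identity component $G$ of $\prod G_i$ is thus linear algebraic. Put $Y=\prod Y_i$, and now let $E\to X$ be the fibre product of the $E_i$, with section $s=(s_i)$. As $X$ is simply connected, $E=\Pi\times^GY$ for a principal $G$-bundle $\Pi\to X$ with a holomorphic connection. By Chern--Weil theory for the reductive quotient of $G$, the characteristic classes of $\Pi$ are represented by holomorphic forms. The rational ones therefore vanish in positive degree, by Hodge symmetry (compare [A]).

Let $Y_G\to BG$ be the Borel construction. The first non-zero differential of its Serre spectral sequence would give a non-zero derivation of $H^*(Y)$ of negative degree. By Lemma 8 the sequence degenerates, so $H^*(Y)$ is the quotient of $H^*(Y_G)$ by the ideal generated by $H^{>0}(BG)$. The classifying map $E\to Y_G$ kills this ideal. It thus induces a morphism of graded algebras $\theta:H^*(Y)\to H^*(E)$, which is a section of the restriction to the fibre. Put
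$$\psi=s^*\circ\theta:H^*(Y)\longrightarrow H^*(X).$$
By (T2), $\psi$ sends the Chern classes of $Y_i$ to those of $V_i$.

The algebra section $\theta$ is unique, even over $\C$. Indeed, it identifies $H^*(E)$ with $H^*(X)\otimes H^*(Y)$, by the Leray--Hirsch theorem. For another algebra section, the terms of lowest degree in $H^*(X)$ of its difference with $\theta$ would be derivations of $H^*(Y)$ of negative degree. Now $E$ is K\"ahler, being a holomorphic fibre bundle with simply connected compact K\"ahler base and fibre ([Bl]). By uniqueness, $\theta$ commutes with the algebra automorphisms that act by $\lambda^p\bar\lambda^q$ on $H^{p,q}$, for $\lambda\in\C^*$. So $\theta$ and $\psi$ are morphisms of Hodge structures.

The section $s$ corresponds to an equivariant map $\tilde s:\Pi\to Y$. By (T2), $\tilde s$ is a submersion, and the horizontal subbundle of $\Pi$ is a connection on it. By (T3), every path in $Y$ along which only one coordinate moves has horizontal lifts. Transport along radii, one factor after another, shows that $\tilde s$ is a locally trivial fibration. Put $F=\prod f_i^{-1}(o_i)\subset Y$ and $F'=q^{-1}(o)\subset X$. Since $F'\subset\Lambda_i$ for all $i$, the bundle $\Pi$ is trivial over $F'$. In this trivialization $s$ is an isomorphism $F'\to F$, by Lemma 5. By (\ref{locus}),
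$$\tilde s^{-1}(F)=\Pi|_{F'}=F'\times G,\qquad \tilde s(x,g)=g^{-1}s(x).$$

This has two consequences. First, $F$ is $G$-invariant and $\tilde s$ is transverse to it, so $\psi[F]=[F']$. Moreover $\psi(\alpha)|_{F'}=s^*(\alpha|_F)$ for all $\alpha\in H^*(Y)$. Hence
$$\int_X\psi([F]\,\alpha)=\int_F\alpha ,$$
and $\psi$ is non-zero in top degree. By Poincar\'e duality on $Y$, it is injective. Second, the fibre of $\tilde s$ is isomorphic to $G$. Write $b(\cdot)$ for the sum of the Betti numbers. The Serre spectral sequence of $\tilde s$ gives $b(\Pi)\le b(Y)\,b(G)$. That of $\Pi\to X$ degenerates, because the generators of $H^*(G)$ transgress to characteristic classes. So $b(\Pi)=b(X)\,b(G)$. Thus $b(X)\le b(Y)$, and $\psi$ is an isomorphism.

The last assertion follows from the formality of compact K\"ahler manifolds ([DGMS]).

\bigskip
\noindent\textbf{Remark 1}.---Suppose that the $V_i$ are line bundles. Each $Y_i$ is then a curve and $Y_i^0=Y_i$, so $M^0=M$ by (\ref{locus}). As $Z$ is not uniruled, each $B_i$ is a point, $\C$ or $\Delta$. By Theorem 1(c), $\tilde X$ is a $(\mathbb P^1)^r$-bundle over a contractible Stein manifold, and this bundle is trivial by Grauert's theorem. We recover the result of [BPT] that $\tilde X$ is a product of curves.

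\bigskip
\noindent\textbf{Remark 2}.---The twisting cannot be dropped from Theorem 1. A holomorphic connection on a projective bundle splits the tangent bundle of its total space, and the horizontal summand is integrable only if the connection is flat. Beauville's example on the product of an abelian surface and $\mathbb P^1$ is of this kind ([Be]). When the summands have higher rank, we do not claim that $\tilde X$ is isomorphic to $\prod Y_i$ by some map that ignores the decomposition. We also prove no analogue of Theorem 3 when $\tilde X$ is not compact.

\bigskip
\centerline{\textsc{References}}
\bigskip
{\parindent=0pt \parskip=5pt

[A] M. F. Atiyah, \emph{Complex analytic connections in fibre bundles}, Trans. Amer. Math. Soc., 85, 181--207, 1957.

[Be] A. Beauville, \emph{Complex manifolds with split tangent bundle}, Complex analysis and algebraic geometry, de Gruyter, 61--70, 2000.

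[Bl] A. Blanchard, \emph{Sur les vari\'et\'es analytiques complexes}, Ann. Sci. \'Ecole Norm. Sup., 73, 157--202, 1956.

[BH] R. Blumenthal, J. Hebda, \emph{Ehresmann connections for foliations}, Indiana Univ. Math. J., 33, 597--611, 1984.

[BDPP] S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom., 22, 201--248, 2013.

[BPT] M. Brunella, J. V. Pereira, F. Touzet, \emph{K\"ahler manifolds with split tangent bundle}, Bull. Soc. Math. France, 134, 241--252, 2006.

[C] F. Campana, \emph{Orbifolds, special varieties and classification theory}, and its \emph{Appendix}, Ann. Inst. Fourier, 54, 499--630 and 631--665, 2004.

[CP] F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES, 129, 1--49, 2019.

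[CaP] J. Cao, M. P\u aun, \emph{Remarks on relative canonical bundles and algebraicity criteria for foliations in K\"ahler context}, arXiv:2502.02183.

[DGMS] P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math., 29, 245--274, 1975.

[De] J.-P. Demailly, \emph{On the Frobenius integrability of certain holomorphic $p$-forms}, Complex geometry (G\"ottingen, 2000), Springer, 93--98, 2002.

[Dr] S. Druel, \emph{Vari\'et\'es alg\'ebriques dont le fibr\'e tangent est totalement d\'ecompos\'e}, J. Reine Angew. Math., 522, 161--171, 2000.

[DPPT] S. Druel, J. V. Pereira, B. Pym, F. Touzet, \emph{A global Weinstein splitting theorem for holomorphic Poisson manifolds}, Geom. Topol., 26, 2831--2853, 2022.

[E] C. Ehresmann, \emph{Les connexions infinit\'esimales dans un espace fibr\'e diff\'erentiable}, Colloque de topologie (Bruxelles, 1950), 29--55, 1951.

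[F] A. Fujiki, \emph{On automorphism groups of compact K\"ahler manifolds}, Invent. Math., 44, 225--258, 1978.

[GHS] T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc., 16, 57--67, 2003.

[H1] A. H\"oring, \emph{Uniruled varieties with split tangent bundle}, Math. Z., 256, 465--479, 2007.

[H2] A. H\"oring, \emph{The structure of uniruled manifolds with split tangent bundle}, Osaka J. Math., 45, 1067--1084, 2008.

[I] S. Ivashkovich, \emph{The Hartogs-type extension theorem for meromorphic maps into compact K\"ahler manifolds}, Invent. Math., 109, 47--54, 1992.

[K] J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

[MS] D. McDuff, D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, Amer. Math. Soc. Colloq. Publ., 52, 2004.

[O1] OpenAI, \emph{Universal-cover splitting for compact K\"ahler manifolds}, preprint, github.com/openai/math, September 2026.

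[O2] OpenAI, \emph{Integrability of split tangent bundles on rationally connected manifolds}, preprint, github.com/openai/math, September 2026.

[Ou] W. Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

}
\end{document}
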